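# Infinite trajectories in the Lorentz mirror model in every dimension $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the Lorentz mirror model on $\mathbb Z^d$, $d\ge3$, has infinite trajectories when the mirror density is small. The density of infinite trajectories tends to one as the mirror density tends to zero. We also prove that infinite trajectories exist at full mirror density in high dimension. In both regimes, the expected number of infinite trajectories meeting a box of side $L$ is at least $cL^{d-2}$, the order predicted by Ohm's law. It follows that in high dimension the greedy random walk of Orenshtein and Shinkar almost surely repeats an edge only finitely many times.

## 1. Introduction

Let $0<p\le1$. Each vertex of $\mathbb Z^d$ is independently a *mirror* with probability $p$. At each mirror, the $2d$ incident edges are paired by an independent uniform perfect matching. At every other vertex, opposite edges are paired. Following the pairs partitions the edges into *trajectories*, each closed or bi-infinite. Let $\theta(d,p)$ be the probability that a given edge lies on an infinite trajectory.

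The planar model is due to Ruijgrok and Cohen [11]; the formulation above is that of [3]. A folklore conjecture says that all trajectories are closed when $d=2$, and that infinite trajectories exist when $d\ge3$ and $p$ is small [3, 12].

The *greedy random walk* of Orenshtein and Shinkar [9] crosses a uniformly chosen uncrossed edge at its current vertex. If there is none, it takes a simple random walk step. Its greedy phases trace the trajectories of the model with $p=1$. Following an observation of Angel, it is shown in [9] that recurrence of this walk on $\mathbb Z^2$ is equivalent to $\theta(2,1)=0$. Transience for $d\ge3$ is also proved there, by an argument that does not decide whether a greedy phase can last forever.

### Previous results

- Elboim, Gloria and Hernández [3] proved that for $d\ge4$ and small $p$, a trajectory is diffusive up to time $\exp(\log^2(1/p))$, and closes before that time with probability at most $p^{1/3}$. Dimension four is critical for their method. They expect that infinite times can be reached for $d\ge5$ by adapting the work of Elboim and Sly [4] on the interchange process.
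- In the plane, Kozma and Sidoravicius [5] proved that the light reaches distance $n$ with probability at least $1/(2n+1)$.
- For $d\ge3$, the number of trajectories crossing a region of size $L$ is predicted to have order $L^{d-2}$ [2, 6]. Lefevere and Tasaki [6] proved this for a hierarchical version of the model.

To my knowledge, $\theta(d,p)>0$ was not previously known for any $d\ge2$ and $p>0$.

### New results

**Theorem 1.** For every $d\ge3$, we have $\theta(d,p)\to1$ as $p\to0$. In particular, infinite trajectories exist almost surely for all sufficiently small $p$.

**Theorem 2.** We have $\theta(d,1)\to1$ as $d\to\infty$.

**Theorem 3.** Suppose that $d\ge3$ and $p\le p_0(d)$, or that $p=1$ and $d\ge d_0$, for suitable constants $p_0(d)>0$ and $d_0$. Let $\mathcal N_L$ be the number of infinite trajectories meeting $[-L,L]^d$. There is $c=c(d,p)>0$ such that $\mathbb E\mathcal N_L\ge cL^{d-2}$ for all large $L$.

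**Corollary 4.** For $d\ge d_0$, the greedy random walk on $\mathbb Z^d$ almost surely makes only finitely many steps along previously crossed edges. With probability at least $1-e^{-cd}$ it makes none, where $c>0$ is absolute.

The almost sure statement in Theorem 1 follows from $\theta>0$ by ergodicity. We do not prove a central limit theorem or an upper bound matching Theorem 3. The planar problem, and the case $p=1$ in low dimensions, remain open.

### Method and credits

The proof uses no estimate on the long-time displacement of a trajectory. It has three main steps.

1. Orient the trajectories that reach the boundary, and condition on the directed graph they form. Their connection probabilities are then exactly harmonic on that graph (Section 3).
2. Deduce that a small number of long loops is exponentially unlikely to have many contacts with a well-conducting part of that graph (Section 4).
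3. Show that the outer boundary of any obstacle contains many points that conduct well to infinity. This gives a Peierls argument, and it is where three dimensions are needed (Section 5).

Sections 6 and 7 supply the local estimates in the two regimes. Section 8 proves Theorem 3.

Through the BEST theorem, the identity in step 1 is a relative of Chan's Green function identity for rotor walks [1]. I recall a similar conditioning, on the union of the cycles meeting a prescribed set, from work on the Heisenberg ferromagnet, but I have no precise reference. Counting binary trees of boxes is a standard renormalization device; see Ráth [10].

Besides textbook facts and Menger's theorem, we use two inequalities.

- *Cheeger's inequality* [8]. Suppose that a graph on $X$ has degrees at most $\Delta$, and that at least $h|S|$ edges leave every set $S$ with $|S|\le|X|/2$. Then $\sum_{v}(f(v)-\bar f)^2\le 2\Delta h^{-2}\sum_{vw}(f(v)-f(w))^2$, where $\bar f$ is the mean of $f$.
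- *Bounded differences* [7]. If changing any one of $n$ independent variables changes $Z$ by at most $b$, then $\mathbb P(Z\ge\mathbb EZ+a)\le e^{-2a^2/(nb^2)}$.

## 2. Notation

The *mirror graph* $\Gamma$ has the mirrors as vertices. Its edges join consecutive mirrors on axis-parallel lines. Almost surely it is $2d$-regular. Given $\Gamma$, the pairings at its vertices are independent and uniform.

Fix a finite set $\Lambda\subset\mathbb Z^d$. A *loop* is a closed trajectory all of whose mirrors lie in $\Lambda$. An edge of $\Gamma$ is *closed* if it lies on a loop, and *open* otherwise. Let $H$ be the set of open edges. A *test function* is a real function on the mirrors that vanishes outside $\Lambda$. For an edge set $S$, write
$$\mathcal E_S(f)=\sum_{vw\in S}(f(v)-f(w))^2 .$$

All estimates will be uniform in $\Lambda$. As $\Lambda\uparrow\mathbb Z^d$, the state of each edge stabilizes. Bounds on events involving finitely many edges therefore pass to the limit $\Lambda=\mathbb Z^d$, where "open" means "on an infinite trajectory".

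## 3. A harmonic identity

A *network* $K$ is a finite directed graph whose vertices are divided into *terminals* and *interior vertices*. At each interior vertex, the in-degree equals the out-degree. Write $e^-$ and $e^+$ for the tail and head of $e$. An *entry edge* is an edge whose tail is a terminal.

A *routing* is a choice of bijection from incoming to outgoing edges at each interior vertex, **such that no closed circuit is formed**. It partitions the edges into *strands*, each running from a terminal to a terminal.

**Lemma 5.** Suppose that $K$ has a routing, and choose one uniformly. Let $F$ be a set of entry edges. Let $u(e)$ be the probability that $e$ lies on a strand starting in $F$. Then $u$ takes a common value $f(v)$ on all edges leaving an interior vertex $v$. Setting $f=0$ at terminals and isolated vertices, we have
$$\sum_{e\in K}\bigl(u(e)-f(e^+)\bigr)^2=|F|. \tag{1}$$
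In particular, $\mathcal E_{K\setminus F}(f)\le|F|$.

*Proof.* Let $e,e'$ leave the interior vertex $v$. If they lie on different strands, exchange their predecessors. This exchanges the initial parts of the two strands and creates no circuit. If they lie on the same strand, do nothing. This defines an involution on routings which interchanges the starting edges of the strands through $e$ and $e'$. Hence $u(e)=u(e')$.

Every strand enters $v$ as often as it leaves, so $f(v)$ is also the mean of $u$ over the edges entering $v$. Consequently
$$\sum_{e^+=v}\bigl(u(e)-f(v)\bigr)^2=\sum_{e^+=v}u(e)^2-\sum_{e^-=v}u(e)^2 .$$
Sum over interior vertices, and add $u(e)^2$ for each edge entering a terminal. What remains on the right is the sum of $u^2$ over entry edges, which is $|F|$. The last assertion holds because $u(e)=f(e^-)$ for $e\notin F$. ∎

Uniform routings arise in two ways.

**Orienting.** Take a finite undirected graph with terminals, and with independent uniform pairings at its other vertices. Orient each terminal-to-terminal trail by an independent fair coin. Let $K$ be the network formed by these trails. *Given $K$, its routing is uniform.*

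Indeed, the number of these trails is half the number of edge-ends at terminals, so it is not random. The pairings and orientations together are therefore uniform on a finite set. Once we fix $K$ and the pairs involving edges outside $K$, the remaining possibilities correspond bijectively to the routings of $K$.

**Revealing.** In a uniform routing, reveal the successor $a'$ of an entry edge $a$. Delete $a$, and detach the tail of $a'$ to make it a new terminal. *The routing of the new network is conditionally uniform*, since its routings correspond bijectively to the old routings in which $a'$ follows $a$. We can thus explore strands one edge at a time and apply Lemma 5 at every stage.

## 4. Long loops avoid well-conducting sets

**Proposition 6.** For $0<\alpha\le1$ and $A\ge1$ there is $\delta=\delta(\alpha,A)>0$ with the following property. Fix $\Gamma$, $\Lambda$, a finite edge set $E_0$ and a positive number $N\ge|E_0|$. Let $\mathcal A$ be the event that some set $Y\subset E_0$ of closed edges satisfies:

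1. $|Y|\ge\alpha N$;
2. $Y$ is covered by at most $\delta N$ loops;
3. for every test function $f$,
$$\sum_{e\in Y}\min_{v\in e}f(v)^2\le A\,\mathcal E_H(f). \tag{2}$$

Then $\mathbb P(\mathcal A)\le e^{-\delta N}$.

*Proof.* Let $r$ be a multiple of $16$ and put $\delta=\alpha/(4r^6)$. Take $r$ so large that
$$r\ge8A,\qquad r\ge16/\alpha,\qquad 4e\,\delta^{-1}2^{-r/16}\le e^{-1}.$$
Put $s=\lceil\delta N\rceil$ and $J=sr/16$.

*Step 1: choosing cuts.* On $\mathcal A$, orient each covering loop. Divide its $Y$-edges into consecutive groups of $r^6+1$, leaving at most $r^6$ over. The total number of groups is at least
$$\frac{\alpha N-r^6\delta N}{r^6+1}\ge\delta N.$$
Keep $s$ groups, and let $I$ be the set of their first edges, with their directions. There are at most $\binom{2|E_0|}{s}\le(2e/\delta)^s$ possibilities for $I$. Fix one, and let $\mathcal A_I$ be the event that it can arise in this way.

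*Step 2: an experiment.* The following experiment is defined for every configuration. Take the edges of $\Gamma$ with an endpoint in $\Lambda$, and make the vertices outside $\Lambda$ terminals. Cut each edge of $I$ at its midpoint, creating two more terminals. Orient the terminal-to-terminal trails at random, obtaining a network $K$.

The experiment fails unless the forward half of each edge of $I$ is an entry edge. If they all are, mark these $s$ edges, and perform up to $J$ rounds as follows.

Compute $u$ and $f$ from Lemma 5 for the current network, with $F$ the set of marked edges. Let $Z$ be the set of uncut, unmarked edges of $E_0$ in that network with $u(e)\le r^{-2}$. Choose one of the $s$ marks uniformly and independently. Reveal its strand one edge at a time, moving the mark along. The round ends in *success* as soon as the mark has moved onto $r^5$ edges of $Z$. If the strand ends first, the experiment fails.

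Let $\mathcal S$ be the event that all $J$ rounds succeed.

*Step 3: success is unlikely.* Given $K$ and the previous rounds, the current routing is uniform. The expected total number of $Z$-edges on marked strands is $\sum_{e\in Z}u(e)\le Nr^{-2}$. By Markov's inequality, the next round succeeds with conditional probability at most
$$\frac{Nr^{-2}}{s\,r^5}\le\frac4{\alpha r}\le\frac14 .$$
Thus $\mathbb P(\mathcal S)\le4^{-J}$.

*Step 4: success is much more likely on $\mathcal A_I$.* Fix a configuration in $\mathcal A_I$, together with $Y$ and its $s$ groups. The forward halves lie on $s$ distinct trails, so they are all entry edges with probability $2^{-s}$. Suppose this happens. The $i$th marked strand then contains the set $Y_i$ of the $r^6$ uncut edges of group $i$. The marked strands are pieces of loops, so no edge of $H$ is ever cut, marked or deleted.

At the start of a round, let $Y'$ be the set of edges of $\bigcup_iY_i$ not yet reached by a mark. Each $e\in Y'$ has $u(e)=f(e^-)$. The sets $Y'$ and $H$ are disjoint, and all their edges touching $\Lambda$ are unmarked edges of the current network. By (2) and Lemma 5,
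$$\sum_{e\in Y'}u(e)^2\le2A\,\mathcal E_H(f)+2\,\mathcal E_{Y'}(f)\le2As .$$
Therefore
$$|Y'\setminus Z|\le2Asr^4. \tag{3}$$

Call $i$ *suitable* if $Y_i$ has at least $2r^5$ unreached edges, and at least half of the next $2r^5$ of them belong to $Z$. Choosing a suitable index makes the round succeed, and uses at most $2r^5$ edges of $Y_i$.

Suppose all previous choices were suitable. Then at most $2r^5J=sr^6/8$ edges of $\bigcup_iY_i$ have been used. An index with fewer than $2r^5$ unreached edges has used at least $r^6/2$, so there are at most $s/4$ such indices. By (3), at most $2As/r\le s/4$ further indices are unsuitable. The next choice is therefore suitable with probability at least $1/2$.

It follows that $2^{-s-J}\,\mathbb P(\mathcal A_I)\le\mathbb P(\mathcal S)\le4^{-J}$. Summing over $I$,
$$\mathbb P(\mathcal A)\le\bigl(4e\,\delta^{-1}2^{-r/16}\bigr)^s\le e^{-\delta N}.\qquad∎$$

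## 5. A Peierls argument with conductances

Colour each site of $\mathbb Z^3$ *good* or *bad*, and let $M$ be a large absolute constant. The boxes of level $j$ are the sets $M^jz+[0,M^j)^3$, $z\in\mathbb Z^3$. A box of level $j\ge1$ has $M^3$ *children* of level $j-1$. It is *bad* if at least two children are bad, and *good* otherwise. Two boxes of the same level are *adjacent* if they share a face.

Let $g$ be a function on the good sites. Extend it recursively to good boxes, by letting $g(b)$ be the mean over the good children of $b$. For a union $B$ of level-$j$ boxes, put
$$\mathcal D_j(B)=\sum\bigl(g(b)-g(b')\bigr)^2,$$
summed over pairs of adjacent good level-$j$ boxes in $B$. Write $\mathcal D(g)=\mathcal D_0(\mathbb Z^3)$.

We use the fact that a three-dimensional rectangular grid with all sides at least $2$ stays connected after any two vertices are deleted.

**Lemma 7.** If $M$ is large enough, then $\mathcal D_{j+1}(B)\le\frac14\mathcal D_j(B)$ for every union $B$ of level-$(j+1)$ boxes.

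*Proof.* The children of two adjacent good boxes $b,b'$ form a $2M\times M\times M$ grid with at most two bad vertices. Give each bad vertex the value of one of its good neighbours in the grid. Two good vertices at distance at most $3$ are joined by a good path inside a $4\times4\times4$ subgrid. So the extended function has energy at most $C\mathcal D_j(b\cup b')$, with $C$ independent of $M$.

By the Poincaré inequality for the grid, the sum of its squared deviations from its mean is at most $CM^2\mathcal D_j(b\cup b')$. Each of $g(b)$ and $g(b')$ is a mean over at least $M^3-1$ vertices. Hence
$$\bigl(g(b)-g(b')\bigr)^2\le CM^{-1}\mathcal D_j(b\cup b').$$
Sum over pairs, noting that each box belongs to at most six of them. ∎

Fix such an $M$. The good children of a good box $b$ form a connected set. So a good level-$j$ child $b^*$ satisfies $(g(b^*)-g(b))^2\le M^3\mathcal D_j(b)$. By Lemma 7, any chain $b_j\subset b_{j+1}\subset\dots\subset b_k$ of good boxes, indexed by level, satisfies
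$$|g(b_j)-g(b_k)|\le C\,2^{-j}\,\mathcal D_0(b_k)^{1/2}. \tag{4}$$

For a level-$n$ box $b$, choose two children, then two children of each of these, and so on down to level $0$. Let $\mathcal T(b)$ be the family of sets of $2^n$ sites obtained in this way. Then $|\mathcal T(b)|\le M^{6\cdot2^n}$.

Call a finite set $T$ of bad sites *exposed* if one can choose a good neighbour $x'$ of each $x\in T$ so that
$$\sum_{x\in T}g(x')^2\le C_*\,\mathcal D(g)\qquad\text{for all finitely supported }g. \tag{5}$$
Here $C_*$ is the absolute constant produced by the next proof.

**Lemma 8.** If $b$ is bad and all larger boxes containing it are good, then some $T\in\mathcal T(b)$ is exposed.

*Proof.* Let $n$ be the level of $b$. For $j=n,\dots,0$ we construct a set $T_j$ of $2^{n-j}$ bad boxes of level $j$. Each $q\in T_j$ comes with an adjacent good box $q'$. The construction does not depend on $g$. Put
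$$a_j^2=\sum_{q\in T_j}g(q')^2.$$

Start with $T_n=\{b\}$. Let $b'$ be an adjacent box with the same parent. It is good, because that parent is good. Since $g$ has finite support, its values on the ancestors of $b$ tend to zero. So (4) gives $a_n\le C2^{-n}\mathcal D(g)^{1/2}$.

Given $q\in T_j$ with $j\ge1$, consider the grid formed by the children of $q$ and $q'$. Let $U$ be the connected component of good vertices that contains the good children of $q'$. At least two bad children of $q$ are adjacent to $U$. Otherwise $U$ would have at most two outside neighbours, at most one in each box, and deleting them would separate $U$ from another bad child of $q$.

Put two such children in $T_{j-1}$, each with a chosen neighbour in $U$. On $U$ we have $(g-g(q'))^2\le2M^3\mathcal D_{j-1}(q\cup q')$. Each box lies in at most six of the pairs $\{q,q'\}$. The triangle inequality in $\ell^2$ and Lemma 7 now give
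$$a_{j-1}\le\sqrt2\,a_j+C2^{-j}\mathcal D(g)^{1/2}.$$
Iterating, $a_0\le C\sum_{j\ge0}2^{-j/2}\,\mathcal D(g)^{1/2}$. Take $T=T_0$. ∎

**Proposition 9.** Consider a random colouring in which some bad sites are declared *irregular*, and all other sites *regular*. Suppose that only finitely many regular sites are bad. Suppose also that, for some $\varepsilon\le M^{-6}/4$ and every nonempty finite $T\subset\mathbb Z^3$,
$$\mathbb P(\text{at least half of }T\text{ is irregular})\le\varepsilon^{|T|}, \tag{6}$$
$$\mathbb P(T\text{ is exposed and more than half of it is regular})\le\varepsilon^{|T|}. \tag{7}$$
Then every level-$n$ box is bad with probability at most $4(M^6\varepsilon)^{2^n}$.

*Proof.* Suppose $b_n$ is bad, and let $b_j$, $j>n$, be its ancestors. If there is a last bad $b_j$, Lemma 8 gives an exposed $T\in\mathcal T(b_j)$. Otherwise, for arbitrarily large $j$, some $T\in\mathcal T(b_j)$ consists of bad sites. For large $j$, at least half of those sites are irregular.

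In both cases the event in (6) or (7) occurs for some $j\ge n$ and some $T\in\mathcal T(b_j)$. The probability of this is at most $\sum_{j\ge n}2(M^6\varepsilon)^{2^j}\le4(M^6\varepsilon)^{2^n}$. ∎

## 6. Low density: proof of Theorem 1

Fix $d\ge3$, and identify $\mathbb Z^3$ with $\mathbb Z^3\times\{0\}\subset\mathbb Z^d$. We first choose a large $\lambda\ge\lambda_0(d)$, then a large integer $t$, and finally let $p\to0$. Set
$$\ell=2\Bigl\lceil\frac\lambda{2p}\Bigr\rceil,\quad \mu=p\ell\in[\lambda,2\lambda],\quad R=\ell^{d-1},\quad D=\mu R,\quad \kappa=\frac1{4d(d+1)},\quad w=(2t^2+1)^d .$$

For $x\in\mathbb Z^3$, let $Q_x=\frac\ell2x+[0,\ell)^d$. The cubes of neighbouring sites overlap in half their volume, and each point lies in at most eight cubes. Let $V_x$ be the set of mirrors in $Q_x$, so that $\mathbb E|V_x|=D$. Let $\Gamma_x$ be the subgraph of $\Gamma$ induced on $V_x$. Let $Q_x^+$ be the set of points within $\ell^\infty$-distance $t^2\ell$ of $Q_x$, and let $W_x$ be its set of mirrors.

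Call a mirror $v$ *tame* if the non-backtracking paths in $\Gamma$ of at most $t$ edges from $v$ use only edges of Euclidean length at most $t\ell$, and have distinct endpoints.

### 6.1 Regular cubes

Call $x$ *regular* if the following hold.

- **(R1)** Each of the six half-cubes $Q_x\cap Q_y$, $y\sim x$, contains between $0.49D$ and $0.51D$ mirrors. Also $|W_x|\le2wD$.
- **(R2)** Suppose $\sigma\ge\lambda^{-2}$, and both $S\subset V_x$ and $V_x\setminus S$ have at least $\sigma D$ elements. Then at least $\kappa\sigma^2D/(8\lambda)$ edges of $\Gamma_x$ join them.
- **(R3)** At most $2^{-t}D$ mirrors of $V_x$ are not tame.

Regularity depends only on the positions of the mirrors in $Q_x^+$.

**Lemma 10.** For fixed $\lambda\ge\lambda_0(d)$ and $t\ge1$, the probability that $x$ is regular tends to $1$ as $p\to0$.

*Proof.* Since $D\to\infty$, (R1) follows from Chebyshev's inequality.

**(R2).** A *rod* is a maximal axis-parallel segment of $Q_x$. There are $dR$ rods. We first show that, for any set $U$ of $m\le dR/2$ rods,
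$$\#\{\text{points lying on a rod in }U\text{ and on a rod outside }U\}\ge2\kappa m\ell. \tag{8}$$
Take independent uniform points $z,z'\in Q_x$, and independently a uniform rod through each. With probability at least $m/(2dR)$, the first rod is in $U$ and the second is not. Change the coordinates of $z$ to those of $z'$ one at a time. This gives $d+1$ points, each uniformly distributed, at which consecutive members of a chain of rods meet. The chain joins the two chosen rods, so on this event one of the $d+1$ points is counted in (8). A union bound proves (8).

Now let $U,U_0$ be disjoint sets of rods with
$$\lambda^{-4}R/4\le|U|=m\le dR/2,\qquad |U_0|\le\kappa m. \tag{9}$$
By (8), at least $\kappa m\ell$ points lie on a rod in $U$ and on a rod outside $U\cup U_0$. The probability that none is a mirror is at most $e^{-\kappa\lambda m}$. For given $m$, there are at most $(edR/m)^{2m}\le(4ed\lambda^4)^{2m}$ pairs $(U,U_0)$. So for large $\lambda$, with probability tending to $1$, every pair satisfying (9) has such a mirror.

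Also with probability tending to $1$, the squares of the numbers of mirrors on the $R$ rods in direction $e_1$ sum to at most $2\mu^2R$. By Cauchy–Schwarz, any set of at least $\sigma D$ mirrors then meets at least $\sigma^2R/2$ rods.

Assume both events hold, and suppose that $S$ violates (R2). Let $U_0$ be the set of rods meeting both $S$ and $V_x\setminus S$. Each contains an edge of the cut, so $|U_0|<\kappa\sigma^2R/4$. Divide the other rods into those that meet $S$ and those that do not. Each class has at least $\sigma^2R/4$ rods, and no mirror lies on rods of both classes. Taking $U$ to be the smaller class gives a pair satisfying (9) without the required mirror, a contradiction.

**(R3).** Let $\xi$ count the pairs consisting of a mirror in $Q_x^+$ and a direction in which the next $t\ell$ sites contain no mirror. Then $\mathbb E\xi\le2dwDe^{-\lambda t}$. For each direction, the count is a sum of $O(D)$ independent bounded variables, one per line. So $\xi\le\mathbb E\xi+o(D)$ with probability tending to $1$.

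At most $(2d)^t\xi$ mirrors of $V_x$ violate the length condition in the definition of tameness. For $\lambda\ge\lambda_0(d)$, we have $(2d)^t\,\mathbb E\xi\le2^{-t-1}D$ for all $t\ge1$.

Every other non-tame mirror of $V_x$ is within graph distance $t$ of a cycle of $\Gamma$ that lies in $Q_x^+$ and has at most $2t$ edges. Such a cycle is an axis-parallel polygon whose $j\le2t$ corners are distinct mirrors. It uses at least two coordinate directions, and each direction imposes a linear constraint on the signed side lengths. There are thus $O(\ell^{d+j-2})$ possible polygons with $j$ corners. The expected number of these cycles is
$$\sum_{j\le2t}O(\ell^{d+j-2}p^j)=O(\ell^{d-2})=o(D).$$
Each accounts for a bounded number of non-tame mirrors, so Markov's inequality completes the proof. ∎

### 6.2 Good cubes conduct

Put $\eta=\kappa/(6400\lambda)$. Call $x$ *good* if it is regular and $\Gamma_x$ has at most $\eta D$ closed edges. Otherwise call it *bad*. Write $H_x$ for the set of open edges of $\Gamma_x$.

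**Lemma 11.** For each good $x$ there is a set $X_x\subset V_x$ with the following properties. For any function $f$ on the mirrors, let $g(x)$ be the mean of $f$ on $X_x$.

(a) If $x\sim y$ are both good, then $D\,(g(x)-g(y))^2\le C\,\mathcal E_{H_x\cup H_y}(f)$.

(b) If $x$ is regular and bad, and $y\sim x$ is good, then $\Gamma_x$ contains a set $Y_x$ of at least $cD$ closed edges such that, for every $f$,
$$\sum_{e\in Y_x}\min_{v\in e}f(v)^2\le C\bigl(D\,g(y)^2+\mathcal E_{H_x\cup H_y}(f)\bigr).$$

The constants $c,C>0$ depend only on $d$ and $\lambda$. In particular, they do not depend on $t$ or $p$.

*Proof.* We use the standard method of extracting an expander. Let $x$ be good. For $S\subset V_x$, let $\partial S$ be the set of edges of $H_x$ leaving $S$. By (R2) with $\sigma=1/20$,
$$|\partial S|<\eta D\quad\Longrightarrow\quad\min(|S|,|V_x\setminus S|)<D/20. \tag{10}$$

Choose $S$ maximal subject to $|S|\le|V_x|/2$ and $|\partial S|\le\eta|S|/2$. The empty set satisfies these conditions. By (10), $|S|<D/20$. Set $X_x=V_x\setminus S$.

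Suppose a nonempty $S'\subset X_x$ with $|S'|\le|X_x|/2$ sends at most $\eta|S'|/2$ open edges to $X_x\setminus S'$. Then
$$|\partial(S\cup S')|\le\eta|S\cup S'|/2<\eta D,$$
while the complement of $S\cup S'$ has more than $D/20$ elements. By (10), $|S\cup S'|<D/20$, contradicting maximality. Cheeger's inequality therefore gives
$$\sum_{v\in X_x}\bigl(f(v)-g(x)\bigr)^2\le C\,\mathcal E_{H_x}(f). \tag{11}$$

For adjacent good sites, (R1) gives $|X_x\cap X_y|\ge0.39D$. Applying (11) at both sites proves (a).

For (b), let $X=X_y\cap V_x$, so that $|X|\ge0.44D$. Let $Z$ be the set of endpoints of closed edges of $\Gamma_x$, so that $|Z|\ge\eta D/d$. Put $\sigma=\eta/(2d)$, which exceeds $\lambda^{-2}$ for large $\lambda$.

Let $B$ be a vertex set meeting every path from $X$ to $Z$ in $\Gamma_x$. Suppose $|B|\le\sigma D$, and let $S$ be the set of vertices reachable from $Z\setminus B$ while avoiding $B$. Then $|S|\ge\sigma D$ and $S\cap X=\varnothing$. Every edge leaving $S$ ends in $B$, so (R2) gives $2d|B|\ge\kappa\sigma^2D/(8\lambda)$. Thus $|B|\ge cD$ in all cases.

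By Menger's theorem, there are at least $cD$ vertex-disjoint paths from $X$ to $Z$. Stop each at its first vertex in $Z$, so that all its edges are open. Since $|V_x|\le1.02D$, at least half of these paths have at most $C$ edges. If such a path $\gamma$ runs from $v$ to $z$, then
$$f(z)^2\le3g(y)^2+3\bigl(f(v)-g(y)\bigr)^2+3C\,\mathcal E_\gamma(f).$$
Choose a closed edge of $\Gamma_x$ at each such $z$, and let $Y_x$ be the set of chosen edges. Each edge is chosen at most twice. Summing over the paths and using (11) at $y$ proves (b). ∎

### 6.3 There are few loops

**Lemma 12.** Given $\delta>0$, there are $t$ and $c>0$, independent of $p$, with the following property. Fix $\Gamma$ and a set $T'$ of $k$ regular sites. Let $\mathcal L$ be the number of loops that use an edge of $\bigcup_{x\in T'}\Gamma_x$. Then $\mathbb P(\mathcal L>\delta Dk)\le e^{-cDk}$.

*Proof.* Let $W=\bigcup_{x\in T'}W_x$, so that $|W|\le2wDk$. Condition on all pairings outside $W$. Put $m=\lceil1.1^t\rceil$, and call a loop *short* if it makes at most $m$ visits to $W$. Each mirror is visited $d$ times in total, so at most $d|W|/m$ loops are not short.

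Let $v\in V_x$ be tame, with $x\in T'$, and let $e$ be an edge at $v$. We claim that
$$\mathbb P(e\text{ lies on a short loop})\le m\,(0.7)^{t-1}. \tag{12}$$

The non-backtracking paths of at most $t$ edges from $v$ form a tree with vertices in $W$. It contains every edge at each of its vertices of depth less than $t$. Follow the trajectory leaving $v$ along $e$. Stop at its first return to $v$ or its $m$th arrival in $W$, whichever comes first. Let $N_j$ count its steps along tree edges from depth $j$ to depth $j-1$. Then $N_t\le m$, and the event in (12) implies $N_1\ge1$.

Suppose the trajectory steps from a vertex $z$ of depth $j$, $1\le j<t$, to its parent. No edge is used twice, so this happens at most once for each $z$, and all earlier arrivals at $z$ were from its children. There are two possibilities.

- The step follows the first arrival at $z$. Given that arrival, it has probability $1/(2d-1)$.
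- The trajectory has arrived at $z$ from its children at least twice.

Hence
$$\mathbb EN_j\le\Bigl(\frac1{2d-1}+\frac12\Bigr)\mathbb EN_{j+1}\le0.7\,\mathbb EN_{j+1},$$
which proves (12).

Using (R3) for the loops through non-tame mirrors, we obtain
$$\mathbb E\mathcal L\le\Bigl(\frac{2dw}m+d\,2^{-t}+3dm\,(0.7)^{t-1}\Bigr)Dk\le\frac{\delta Dk}2$$
for large $t$. Changing the pairing at one mirror changes $\mathcal L$ by at most $d$. The bounded differences inequality, applied to the pairings in $W$, completes the proof. ∎

### 6.4 Conclusion

We verify the hypotheses of Proposition 9. Only finitely many regular sites are bad, because $\Lambda$ is finite.

Condition on $\Gamma$. Suppose the set $T'$ of regular sites of $T$ has size $k>|T|/2$. Let $E_0$ be the edge set of $\bigcup_{x\in T'}\Gamma_x$, and let $N=2dDk\ge|E_0|$.

Summing Lemma 11(a) gives
$$D\,\mathcal D(g)\le C\,\mathcal E_H(f). \tag{13}$$
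If $T$ is exposed, apply Lemma 11(b) to each $x\in T'$ and its chosen neighbour $x'$, and put $Y=\bigcup_{x\in T'}Y_x$. By (5), (13) and the bounded overlap of the cubes, $|Y|\ge\alpha N$ and (2) holds. The constants $\alpha$ and $A$ depend only on $d$ and $\lambda$.

Now take $\delta=\delta(\alpha,A)$ from Proposition 6, and then take $t$ from Lemma 12. Either more than $\delta Dk$ loops meet $E_0$, or the event of Proposition 6 occurs. Thus
$$\mathbb P(T\text{ is exposed}\mid\Gamma)\le e^{-cDk}+e^{-\delta N}.$$
Since $D\to\infty$, this proves (7) with $\varepsilon\to0$ as $p\to0$.

Sites in one residue class modulo $4t^2+2$ have disjoint cubes $Q_x^+$. If $q$ is the probability that a site is irregular, the probability in (6) is therefore at most
$$2^{|T|}\,q^{|T|/(2(4t^2+2)^3)}.$$
By Lemma 10, (6) also holds with $\varepsilon\to0$.

Apply Proposition 9 and let $\Lambda\uparrow\mathbb Z^d$. With probability tending to $1$ as $p\to0$, at most $\eta D$ edges of $\Gamma_0$ lie on finite trajectories.

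It remains to pass from edges of $\Gamma$ to lattice edges. Let $h=\lceil\ell/\sqrt\lambda\,\rceil$. For $z\in Q_0$, consider the lattice edge $\{z,z+e_1\}$ and the $h$ nearest sites on each side of its midpoint, along its line. Both sides contain a mirror except with probability at most $2e^{-\sqrt\lambda}$. For all but a fraction $2h/\ell$ of the points $z$, these $2h$ sites lie in $Q_0$. When both things hold, the lattice edge is part of an edge of $\Gamma_0$ of length at most $2h$.

Any $\eta D$ edges of that length cover at most $2h\eta D\le2h\ell^{d-1}$ lattice edges. Averaging over $z$ gives
$$\limsup_{p\to0}\bigl(1-\theta(d,p)\bigr)\le4\lambda^{-1/2}+2e^{-\sqrt\lambda}.$$
Since $\lambda$ can be arbitrarily large, Theorem 1 follows. ∎

## 7. High dimension and the greedy walk

### Proof of Theorem 2

Now $p=1$ and $\Gamma=\mathbb Z^d$. Fix $\eta\in(0,1/2]$. Constants in this proof depend only on $\eta$. Put $D=d-3$ and
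$$\tau_0=1,\qquad\tau_1=1-\eta,\qquad\tau_2=\tau_1/20,\qquad\tau_3=\tau_2/20.$$

For $x\in\mathbb Z^3$ and $a\in\{\pm e_1,\pm e_2,\pm e_3\}$, the *bridges* from $x$ in direction $a$ are the $D$ paths
$$x,\quad x+e_i,\quad x+e_i+a,\quad x+a\qquad(4\le i\le d).$$
A bridge is *$j$-open* if its first $j$ edges are open. Call $x$ *good* if, for every $a$ and every $j\le3$, at least $\tau_jD$ of these bridges are $j$-open. Otherwise call it *bad*. All sites are declared regular, and only finitely many are bad.

A good site is joined to each of its six neighbours by at least $\tau_3D$ fully open bridges. Each edge lies in at most twelve bridges. Hence
$$D\sum_{x\text{ good}}\ \sum_{y\in\mathbb Z^3,\ y\sim x}\bigl(f(x)-f(y)\bigr)^2\le C\,\mathcal E_H(f). \tag{14}$$
Take $g$ to be the restriction of $f$ to the good sites. By (5) and (14), every exposed set $T$ satisfies
$$D\sum_{x\in T}f(x)^2\le C\,\mathcal E_H(f)\qquad\text{for all test functions }f. \tag{15}$$

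We verify (7). Each bad site has a *type* $(a,j)$: at least $\tau_{j-1}D$ of its bridges in direction $a$ are $(j-1)$-open, but fewer than $\tau_jD$ are $j$-open. An exposed $T$ thus contains a set $T'$ with $|T'|\ge|T|/36$ whose sites have a common type and the same parity of coordinate sum. There are at most $18\cdot2^{|T|}$ choices of $(T',a,j)$. Fix one, and work on the event that $T$ is exposed and all sites of $T'$ have type $(a,j)$.

The $n=D|T'|$ bridges from $T'$ in direction $a$ are edge-disjoint and have distinct inner vertices. Let $E_0$ be their edge set, and put $N=3n$. Call a bridge *blocked* if it is $(j-1)$-open but not $j$-open. Let $Y_0$ consist of the $j$th edges of the blocked bridges. Then $|Y_0|\ge(\tau_{j-1}-\tau_j)n$.

Each edge of $Y_0$ is joined to its site of $T'$ by at most two open edges of its own bridge. By (15), the set $Y_0$ and all its subsets satisfy (2) with a constant $A$. Take $\delta$ from Proposition 6 with this $A$ and $\alpha=\min_i(\tau_{i-1}-\tau_i)/6$.

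Call a loop *light* if it has fewer than $1/\delta$ edges in $E_0$. At most $\delta N$ loops are not light. By Proposition 6, outside an event of probability $e^{-\delta N}$, at least half of $Y_0$ lies on light loops. We bound the probability of this remaining case.

**Case $j=1$.** At least $\delta\eta n/2$ loops pass through $T'$. Condition on the pairings outside $T'$, and reveal the pairs at $T'$ one at a time. At a vertex with $2i$ unpaired edge-ends, the partner of a given end is uniform among $2i-1$ choices, and at most one choice completes a loop. So the number $\mathcal L$ of loops through $T'$ satisfies
$$\mathbb Ee^{\mathcal L}\le\prod_{i=1}^d\Bigl(1+\frac{e-1}{2i-1}\Bigr)^{|T'|}\le e^{2(1+\log d)|T'|}.$$
For large $d$, this case has probability at most $e^{-cn}$.

**Case $j\in\{2,3\}$.** At least $9\tau_jn$ blocked bridges have their $j$th edge on a light loop. Let $s=\lfloor\delta\tau_jn\rfloor$. There are at least $(8\tau_jn)^s$ sequences of $s$ such bridges whose $j$th edges lie on distinct loops.

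For each bridge in the sequence, exchange the partners of its $(j-1)$th and $j$th edges at their common vertex. Each exchange splices one light loop into an open trajectory. In the resulting configuration all $s$ chosen bridges are $j$-open, and at most $\tau_jn+s/\delta\le2\tau_jn$ of the $n$ bridges are $j$-open.

A resulting configuration therefore arises from at most $(2\tau_jn)^s$ sequences. Together with the sequence, it determines the original configuration. All configurations of pairings in $\Lambda$ are equally likely, so this case has probability at most $4^{-s}\le4e^{-cn}$.

Altogether, (7) holds with $\varepsilon=Ce^{-cd}$ for large $d$. Proposition 9, followed by $\Lambda\uparrow\mathbb Z^d$, gives
$$\mathbb P(0\text{ is good})\ge1-Ce^{-cd}. \tag{16}$$
If $0$ is good, at least $(1-\eta)D$ of the edges $\{0,e_i\}$, $4\le i\le d$, lie on infinite trajectories. So $\liminf_{d\to\infty}\theta(d,1)\ge1-\eta$, and $\eta$ was arbitrary. ∎

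### Proof of Corollary 4

Take the mirror model with $p=1$ and an independent simple random walk $(S_n)$ started at $0$. We construct a walk in stages. Stage $n$ begins at $S_n$. While $S_n$ has an uncrossed edge, the walker leaves along a uniformly chosen one and follows the pairings until it returns to $S_n$. When no uncrossed edge remains at $S_n$, it steps to $S_{n+1}$.

By induction, the edges crossed before stage $n$ are exactly those of the trajectories through $S_0,\dots,S_{n-1}$. The excursions use only uncrossed edges. When an excursion arrives at $z\ne S_n$, the edges used on earlier visits to $z$ are paired with one another, and the rest of the pairing at $z$ is conditionally uniform. The next edge is therefore uniform among the uncrossed ones. So this is the greedy random walk.

Stage $n$ lasts forever exactly when $S_n$ lies on an infinite trajectory. The only steps that repeat an edge are the steps $S_n\to S_{n+1}$. Their number is thus the first $n$ for which $S_n$ lies on an infinite trajectory.

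By (16) with $\eta=1/2$, this number is zero with probability at least $1-e^{-cd}$ for large $d$. It is almost surely finite, because an i.i.d. environment seen from an independent simple random walk is stationary and ergodic. ∎

## 8. The Ohmic lower bound: proof of Theorem 3

In this section $H$ is the set of edges of $\Gamma$ on infinite trajectories, and constants may depend on $d$ and $p$. Let $B_L=[-L,L]^d$, and define
$$\operatorname{cap}_L=\inf\{\mathcal E_H(f):\ f\text{ is finitely supported and equals }1\text{ on the mirrors of }B_L\}.$$

**Step 1: $2\,\mathbb E\mathcal N_L\ge\mathbb E\operatorname{cap}_L$.** For $\rho>L$, take the edges of $\Gamma$ with an endpoint in $B_\rho$. Make the mirrors in $B_L$ *inner* terminals, and those outside $B_\rho$ *outer* terminals. Orient the terminal-to-terminal trails at random, obtaining a network $K$. Let $F$ and $F'$ be the sets of edges leaving and entering inner terminals.

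Apply Lemma 5, and let $\tilde f$ be $f$ with its values at inner terminals changed to $1$. By (1),
$$\mathcal E_K(\tilde f)=|F|+|F'|-2\sum_{e\in F'}u(e).$$
The right side is the conditional expectation, given $K$, of the number of strands with one inner and one outer end. The left side is at least $\operatorname{cap}_L$, because $K$ contains every edge of $H$ with an endpoint in $B_\rho$.

The number of these strands is at most $2d|B_L|$. As $\rho\to\infty$, it converges to twice the number of infinite trajectories through mirrors of $B_L$. Bounded convergence proves the claim.

**Step 2: $\mathbb E\operatorname{cap}_L\ge cL^{d-2}$.** Use the colouring of Section 6 or 7 with $\Lambda=\mathbb Z^d$. In the second case set $\ell=2$. Proposition 9 shows that each level-$j$ box is bad with probability at most $4\cdot4^{-2^j}$.

The proofs of (13) and (14) use only edges in the slab $\Sigma=\mathbb Z^3\times[0,\ell)^{d-3}$. Let $n$ be maximal with $\ell M^n\le L$, and put $b=[0,M^n)^3$. Every $f$ admissible for $\operatorname{cap}_L$ then yields a finitely supported $g$ that equals $1$ on the good sites of $b$ and satisfies
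$$\mathcal D(g)\le C\,\mathcal E_{H\cap\Sigma}(f). \tag{17}$$

For $x\in\mathbb Z^3$, let $x_j$ be the level-$j$ box containing $x$. Let $\nu(x)$ be the least $j$ such that $x_i$ is good for all $i\ge j$. The bound on bad boxes gives $\sup_x\mathbb EM^{4\nu(x)}<\infty$. Define
$$\tilde g(x)=g\bigl(x_{\nu(x)}\bigr).$$

By Borel–Cantelli, almost surely every site lies in only finitely many boxes that have a bad child. It follows that $\tilde g$ has finite support. If $b$ and all its ancestors are good, then $\tilde g=1$ on $b$. This event has probability tending to $1$ as $L\to\infty$.

For neighbours $x,y$, put $j=\nu_{xy}=\max(\nu(x),\nu(y))$. By (4) and Lemma 7,
$$\bigl(\tilde g(x)-\tilde g(y)\bigr)^2\le C\,\mathcal D_0(x_j\cup y_j).$$
For fixed $j$, a given edge lies in $x_j\cup y_j$ for at most $CM^{3j}$ pairs $xy$. Therefore
$$\sum_{x\sim y}M^{-4\nu_{xy}}\bigl(\tilde g(x)-\tilde g(y)\bigr)^2\le C\,\mathcal D(g). \tag{18}$$

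A cube of side $M^n$ in $\mathbb Z^3$ has capacity of order $M^n$. So there is a deterministic unit flow $\phi$ from $b$ to infinity with $\sum\phi_{xy}^2\le CM^{-n}$. By Markov's inequality, with probability at least $3/4$ we have
$$\Phi:=\sum_{x\sim y}\phi_{xy}^2M^{4\nu_{xy}}\le CM^{-n}.$$
When $\tilde g=1$ on $b$, summation by parts, Cauchy–Schwarz and (18) give
$$1=\Bigl(\sum_{x\sim y}\phi_{xy}\bigl(\tilde g(x)-\tilde g(y)\bigr)\Bigr)^2\le C\,\Phi\,\mathcal D(g).$$

Combining this with (17), for large $L$ there is an event of probability at least $1/2$ on which every admissible $f$ satisfies $\mathcal E_{H\cap\Sigma}(f)\ge cL$.

The same holds for each translate of $\Sigma$ whose last $d-3$ coordinates stay in $[-L,L]$. There are at least $cL^{d-3}$ disjoint such translates. Summing over them gives $\mathbb E\operatorname{cap}_L\ge cL^{d-2}$, and Step 1 completes the proof. ∎
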